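\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fin}{\hfill$\Box$\medbreak}

\title{\sc On rational integrals of geodesic flows and Liouville metrics on $T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} {\small Locally, a geodesic flow on a surface can have an irreducible
integral rational in momenta of any degree. We prove that, outside a countable set of
conformal classes, every metric on the two-torus with a rational integral is a
Liouville metric. No condition is imposed on the degree of the integral or on its
critical points. In degree at most three there are no exceptional classes.}

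\section{Introduction}

Let $T=\C/\Lambda$ be a torus with a $C^\infty$ metric
$$ds^2=\lambda\,dz\,d\bar z,\qquad z=x+iy .$$
Up to a constant factor, the Hamiltonian of its geodesic flow is
$H=p_zp_{\bar z}/\lambda$. We call $ds^2$ a {\it Liouville metric} if
$\lambda=\lambda_1(x)+\lambda_2(y)$ after a rotation of the coordinate $z$. Such a
metric has an integral of degree one or two in momenta.

By a {\it rational integral of degree} $N\ge1$ we mean a function $F$ which is locally
of the form
$$F=P/Q,\qquad Q\{H,P\}=P\{H,Q\},$$
where $P$, $Q$ are real homogeneous polynomials of degree $N$ in momenta, with
$C^\infty$ coefficients, which have no common complex linear factor at any point. In
the real-analytic case every rational function of the momenta which commutes with $H$
and is independent of $H$ leads to such an $F$, see Theorem \ref{analytic}. A homogeneous
polynomial integral $I$ of degree $d$, not divisible by $H$, gives $F=I^2/H^d$, since its
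coefficient at $p_z^d$ is a nonzero constant \cite{Kol}.

Rational integrals go back to Darboux. Kozlov \cite{Koz} proved that irreducible ones
exist locally in all degrees. Local examples and classification results are given in
\cite{AS,AA,Kr1,Kr2}. Kruglikov \cite[Question Q3]{Kr2} asked whether they can be
realized on the torus and on the sphere. On the torus, the question whether they give
anything besides Liouville metrics contains the conjecture on polynomial integrals of
\cite{KD,BKF}. For polynomial integrals, Kozlov and Denisova \cite{KD} treated the case
where $\lambda$ is a trigonometric polynomial, and Bialy and Mironov \cite{BM} described
the elliptic regions in degrees three and four. The phase portrait of an integrable flow
on the torus was studied by Bialy \cite{Bi}.

\medbreak
We prove that {\it a metric on $\C/({\bf Z}+\tau{\bf Z})$ with a rational integral of
degree $N$ is a Liouville metric if $\tau$ is transcendental, and also if $N\le3$}.
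More precisely, an exception can occur only if the lattice contains three pairwise
non-parallel vectors whose mutual angles are multiples of $\pi/n$ for an even $n\le N$
(Theorem \ref{main}). These lattices form countably many conformal classes. We do not
decide the question for them, and we do not consider the sphere.

The proof uses the non-real levels of $F$. They are complex solutions of the eikonal
equation, whose relation to Beltrami equations and caustics was studied by Magnanini and
Talenti \cite{MT}. The complex structure in Section 2 is that of the twistor space of
\cite{LM,BP}. The last assertion of Proposition \ref{levels} is a version of the
constancy of non-real Riemann invariants found in \cite{BM}. Degenerate critical circles
of $F$ are dealt with in Section 4. There we use the classical link between holomorphic
functions and the equation $\det D^2E=1$, see \cite{Jo}.

\section{Complex tori}

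A complex covector with $H=1$ has the form
$$\theta=k\,dz+\frac{\lambda}{k}\,d\bar z ,$$
and it is real if and only if $|k|^2=\lambda$. Put
$D_z=\{k\in\C:\ |k|^2>\lambda(z)\}$. A {\it complex torus} is a smooth function $k$ on $T$
such that $|k|^2>\lambda$ and $\theta$ is closed, i.e.
\begin{equation}
k_{\bar z}=(\lambda/k)_z .
\label{eik}
\end{equation}
The equation $S_zS_{\bar z}=\lambda$ for a primitive $S$ of $\theta$ is elliptic where
$|k|^2>\lambda$. Hence continuous weak solutions of (\ref{eik}) are smooth there.

Let $\langle\,\cdot\,\rangle$ be the mean value with respect to $dx\,dy$. For a unit
vector $e\in\C$ put
$$a=\langle k\rangle,\qquad b=\langle\lambda/k\rangle,\qquad
\xi_e=ae+b\bar e,\qquad w=a-\bar b .$$
Then $\Im\xi_e=\Im(we)$. If $\gamma\in\Lambda$ has direction $e$, then $|\gamma|\xi_e$ is
the period of $\theta$ along $\gamma$. We will repeatedly use that a closed form
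$A\,dz+B\,d\bar z$ on $T$ satisfies
\begin{equation}
\langle|A|^2-|B|^2\rangle=|\langle A\rangle|^2-|\langle B\rangle|^2 .
\label{area}
\end{equation}

\begin{prop}
Two different complex tori $k$, $\tilde k$ have disjoint graphs, and
\begin{equation}
|a-\tilde a|>|b-\tilde b| .
\label{contr}
\end{equation}
The values of $a$ form an open set $\Omega\subset\C$, and $k=k(z;a)$ is holomorphic in
$a$. The set $\Omega$ contains all $a$ with $|a|$ large, and
\begin{equation}
k=a+k_1(z)a^{-1}+O(a^{-3}),\qquad b=O(a^{-1}),\qquad (k_1)_{\bar z}=\lambda_z .
\label{inf}
\end{equation}
\end{prop}

\pf The form
$\theta-\tilde\theta=(k-\tilde k)\bigl(dz-\lambda(k\tilde k)^{-1}d\bar z\bigr)$ is closed and
has type $(1,0)$ for a smooth complex structure on $T$. So it is a holomorphic form on a
torus, and it has no zeros. Now (\ref{contr}) follows from (\ref{area}).

Write $S=az+b\bar z+\chi$ with $\chi$ periodic and $\langle\chi\rangle=0$. The equation is
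$(a+\chi_z)(b+\chi_{\bar z})=\lambda$. Its linearization in $(b,\chi)$, divided by $k$, is
$$(\dot b,\dot\chi)\mapsto \dot b+\dot\chi_{\bar z}+\lambda k^{-2}\dot\chi_z .$$
In H\"older spaces this operator has index zero, and by (\ref{area}) it is injective. The
holomorphic implicit function theorem applies. For large $a$ we replace $(b,\chi)$ by
$(b,\chi)/a$. The equation becomes $(1+a^{-2}\chi_z)(b+\chi_{\bar z})=\lambda$, and the same
theorem at $a^{-2}=0$ gives (\ref{inf}).
\fin

We identify $\Omega$ with the set of complex tori. It is invariant under $k\mapsto-k$. By
(\ref{contr}), each $\xi_e$ is injective on $\Omega$, and $w$ is a diffeomorphism of
$\Omega$ onto its image. For every $z$, the map $a\mapsto k(z;a)$ sends $\Omega$
conformally onto an open set $\Omega_z\subset D_z$. We regard functions on $\Omega$ also
as functions on $\Omega_z$.

From now on $F$ is a rational integral of degree $N$. On $H=1$ it is an even rational
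function $F(z,k)$ of $k$, of degree $2N$, and
\begin{equation}
F(z,\lambda/\bar k)=\overline{F(z,k)} .
\label{real}
\end{equation}
We count $\infty$ as a real value of $F$. The equation $\{H,F\}=0$ reads $XF=0$, where
$$X=\frac{\lambda}{k}\,\partial_z+k\,\partial_{\bar z}+\lambda_z\,\partial_k .$$
Let $Z$ be the bundle over $T$ with fibres $D_z\cup\{\infty\}$. With $\zeta=1/k$, the
commuting fields $X/k$ and $\partial_{\bar\zeta}$ are smooth on $Z$. They span the
$(0,1)$-bundle of a complex structure. The function $F$ is holomorphic on $Z$. The fibres
are complex curves, and a graph is a complex curve exactly when (\ref{eik}) holds.

The restriction of $F$ to a complex torus has degree zero, because the graph is homotopic
to $k=\sqrt\lambda$, where $F$ is real. So it is a constant $f(a)$. The function $f$ is even
and meromorphic on $\Omega\cup\{\infty\}$, and it is nowhere locally constant.

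A {\it limit torus} is a uniform limit of a bounded sequence of complex tori. Its form
$\theta$ is continuous and closed, so $a$, $b$, $w$, $\xi_e$ and $f$ are defined for it. Its
{\it contact set} is $\{z:|k|^2=\lambda\}$. If this set is empty, then $k\in\Omega$.
Otherwise $f(k)$ is real. By (\ref{area}), $w(k)=0$ if and only if the contact set is $T$.

The roots of $F(z,\cdot)=c$ depend continuously on $(z,c)$. Hence the limit tori are
equicontinuous in the spherical metric. The tori (\ref{inf}) fill a neighbourhood of
$k=\infty$. Therefore a set of limit tori is precompact as soon as it is bounded at one
point $z$, or one of $a$, $w$, $\xi_e$ is bounded on it.

\begin{prop}
If $\kappa\in D_z$ and $F(z,\kappa)$ is not real, then $\kappa\in\Omega_z$. At such a point
$F_k=0$ implies $dF=0$.
\label{levels}
\end{prop}

\pf Let $c\ne f(\infty)$ be a non-real regular value of $F$ on $Z$, and let $C$ be a
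component of $\{F=c\}$. It is a compact complex curve. Its normal bundle and $TZ$ are
trivial, so $C$ is a torus.

The form $dz-\lambda k^{-2}d\bar z$ has type $(1,0)$. Hence the projection $C\to T$ is
quasiregular, and by Sto\"\i low's theorem it is a branched covering. At a critical point
$C$ would be tangent to a fibre, so the local degree would be at least two. The
Riemann--Hurwitz formula excludes this. Thus $C$ is the graph of a solution of (\ref{eik})
which is periodic under a sublattice of $\Lambda$. The $\Lambda$-translates of this solution
have the same mean value, and by (\ref{contr}) on the covering torus they coincide. So $C$
is a complex torus.

Regular values are dense, so a limit torus passes through any point where $F$ is not real.
Its contact set is empty. The last assertion follows by differentiating
$F(z,k(z))=c$.
\fin

The set where $F(z,\cdot)$ is real is a finite graph in $\overline{D_z}$, with vertices at
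critical points. Its complement lies in $\Omega_z$. Near a point $\kappa$ of the graph this
complement consists of finitely many {\it sectors}, on each of which $\Im f$ has a fixed
sign.

Suppose that nested connected subsets of $\Omega_z$ shrink to $\kappa$. Then the
corresponding tori converge: at each $z'\in T$ their cluster set is connected and consists
of roots of $F(z',\cdot)=F(z,\kappa)$. In particular, every sector at $\kappa$ determines a
limit torus, and all limit tori through $(z,\kappa)$ arise in this way.

\section{Resonant directions}

We call $c\in\R$ {\it regular} if it is a regular value of $F$ on the real level
$k=\sqrt\lambda\,e^{i\vartheta}$, $\vartheta\in\R$. Regular values are dense in $\R$.

\begin{prop}
Let $k$ be a limit torus whose contact set is neither empty nor $T$, and let $c=f(k)$ be
regular.
\begin{enumerate}
\item[(i)] The contact set is a union of disjoint closed annuli. Their core curves have
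the same class $\pm\gamma\in\Lambda\setminus\{0\}$. Put $e=\gamma/|\gamma|$.
\item[(ii)] For non-real $t$ near $c$ there are complex tori $k_t$ with $f(k_t)=t$ and
$\xi_e(k_t)=h(t)$. Here $h$ is holomorphic near $c$ and real on the real axis. The torus $k$
is one of the limits $k^\pm$ of $k_t$ as $t\to c$, $\pm\Im t>0$.
\item[(iii)] The tori $k^+$ and $k^-$ have the same contact set and coincide outside it. In
particular, $w(k^+)=w(k^-)$.
\end{enumerate}
\label{caustic}
\end{prop}

\pf The real level $L=\{F=c\}$ is a compact invariant surface, hence Lagrangian. The fields
$X$, $\partial_\vartheta$, $[X,\partial_\vartheta]$ form a frame. So at a point of $L$ where
$F_\vartheta=0$ we have
\begin{equation}
X(F_\vartheta)=[X,\partial_\vartheta]F\ne0 .
\label{twist}
\end{equation}
These points therefore form circles transverse to the flow, across which $F_\vartheta$
changes sign. By the Poincar\'e--Hopf theorem the circles cut $L$ into annuli and tori.

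We claim that $F_{\vartheta\vartheta}\ne0$ on the circles. Suppose that $F-c$ has a zero of
order $M\ge3$ on a fibre. Measure $\vartheta$ from this zero, and move $z$ by $\varepsilon$ in
the direction of the flow. From $XF=0$ and (\ref{twist}) we get
$$F-c=A\vartheta^M+B\varepsilon\vartheta+
O(\varepsilon^2+|\varepsilon||\vartheta|^2+|\vartheta|^{M+1}),\qquad A,B\in\R\setminus\{0\}.$$
For small $\varepsilon$ of a suitable sign, $F_\vartheta$ has a zero with
$\vartheta^{M-1}\sim-B\varepsilon/(MA)$ and with $\arg\vartheta$ tending to a value in
$(-\pi,0)$. There $F-c\sim(1-1/M)B\varepsilon\vartheta$ is not real, while $dF\ne0$. This
contradicts Proposition \ref{levels}.

So the circles are simple folds. They project to smooth caustics, which are tangent to the
projected flow. Near a fold point, $F=c$ has two real roots on one side of the caustic and
one root in $D_z$ on the other side.

At a point of $L$ with $F_\vartheta\ne0$ there is only one sector, and on it $\Im f$ has the
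sign of $-F_\vartheta$. At a fold point there are two sectors, with opposite signs of
$\Im f$. Assume that $k$ is a limit of tori with $\Im f>0$; the other case is symmetric. By
continuity, the part of the graph of $k$ over the contact set is a union of closures of
components of $L\cap\{F_\vartheta<0\}$. None of them is a torus, since the contact set is not
$T$. So they project to disjoint embedded annuli. The vector field dual to $\Re\theta$ is
continuous, has no zeros on $T$, and is tangent to their boundaries. Hence these boundaries
are not contractible. This proves (i).

Let $L^+$ be one of these annuli of $L$, and let $L^-$ be adjacent to it along a fold circle.
Choose closed curves $\ell^\pm\subset L^\pm$ parallel to this circle. Along $\ell^\pm$ the root
of $F=t$ is simple, so it is holomorphic in $t$ near $c$. For $\pm\Im t>0$ it belongs to a
complex torus $k_t$. The integrals of $\theta$ over the two displaced curves are holomorphic
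in $t$. For real $t$ they are real, and they are equal because the curves bound an annulus in
a Lagrangian surface. This proves (ii), with $k^+=k$.

The function $h$ is determined by the tori $k_t$ with $\Im t>0$, and $\xi_e$ is injective.
Hence $k^-$ does not depend on the choice of the annulus and of its boundary circle. Therefore
$k^+=k^-$ just outside every boundary circle of the contact set of $k^+$. Where both are
non-real, $\theta^+-\theta^-$ is a holomorphic form for a smooth complex structure. By unique
continuation, $k^+=k^-$ wherever $k^+$ is non-real. Interchanging $k^+$ and $k^-$ gives (iii).
\fin

The directions $\pm e$ which occur in Proposition \ref{caustic} will be called
{\it resonant}. They are directions of lattice vectors.

\begin{prop}
Fix $z\in T$.
\begin{enumerate}
\item[(i)] All limit tori through a point $\kappa\in\overline{D_z}$ have the same $w$. The
resulting function $w(\kappa)$ is continuous on $\overline{D_z}$ and has no zeros in $D_z$.
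\item[(ii)] Points where the value of $F$ is regular are dense in $D_z\setminus\Omega_z$. At
each point of $D_z\setminus\Omega_z$ we have $\Im(we)=0$ for some resonant $e$.
\item[(iii)] Let $\kappa\in D_z$, $|e|=1$ and $\Im(w(\kappa)e)=0$. Then $\xi_e$ extends to a
holomorphic coordinate near $\kappa$, and the points where it is not real lie in $\Omega_z$.
\end{enumerate}
\label{charts}
\end{prop}

\pf Call an interior point of an edge in $D_z$ {\it ordinary} if the value of $F$ there is
regular. Such points are dense in the edges. At an ordinary point the limits of $w$ from the
two sides agree, either because the point lies in $\Omega_z$ or by Proposition
\ref{caustic}(iii). By continuity they agree along all edges in $D_z$, and so for all sectors
at a vertex. This gives (i).

Suppose that all ordinary points in a small disc belong to $\Omega_z$. Then for every $z'$
the function $k(z';\cdot)$ is continuous on the disc, hence holomorphic. It is an open map, so
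$|k(z';\cdot)|^2>\lambda(z')$, and the disc lies in $\Omega_z$. Thus the ordinary points of
$D_z\setminus\Omega_z$ are dense in this set.

Consider an edge containing such a point, with resonant direction $e$. Let
$\kappa\mapsto\kappa^*$ be the reflection in the edge, so that
$F(z,\kappa^*)=\overline{F(z,\kappa)}$. By Proposition \ref{caustic}(ii),
$\xi_e(\kappa^*)=\overline{\xi_e(\kappa)}$ near that point. By analytic continuation this
holds near the whole edge. Since $\Im\xi_e=\Im(we)$ is continuous, it vanishes on the edge,
and $\xi_e$ is holomorphic across it. The closures of these finitely many edges cover
$D_z\setminus\Omega_z$, which proves (ii).

In (iii), all such edges which meet $\kappa$ have direction $\pm e$, because $w(\kappa)\ne0$.
So $\xi_e$ is holomorphic near $\kappa$. It is injective on a dense open subset, hence
injective.
\fin

\begin{prop}
If $e$ is resonant, then $f=\varphi_e(\xi_e)$ near $a=\infty$, where $\varphi_e$ is real on
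the real axis.
\label{refl}
\end{prop}

\pf Rotate $z$ so that $e=1$, and write $f=\varphi(\xi_1)$ on $\Omega$. Call $t\in\R$
{\it good} if there is a disc centred at $t$ whose non-real points lie in $\xi_1(\Omega)$, and
to which $\varphi$ extends meromorphically with real values on the diameter. Good points form
an open set.

Take $k$ and $h$ as in Proposition \ref{caustic}. The function $h$ is injective, so
$t_0=\xi_1(k)$ is good. The number $w(k)$ is real and nonzero. Replacing $k$ by $-k$, we may
assume $w(k)>0$.

Suppose that $t_1>t_0$ is the first point which is not good. There is a limit torus
$\tilde k$ with $\xi_1(\tilde k)=t_1$, and $w(\tilde k)$ is real. By (\ref{contr}),
$$\bigl(w(\tilde k)-w(k)\bigr)(t_1-t_0)=|\tilde a-a|^2-|\tilde b-b|^2\ge0 .$$
Hence $w(\tilde k)>0$, and $\tilde k(z)\in D_z$ for some $z$. By Proposition
\ref{charts}(iii), $\varphi$ is meromorphic in a disc about $t_1$ whose non-real points lie in
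$\xi_1(\Omega)$. It is real to the left of $t_1$, so $t_1$ is good. This contradiction shows
that all $t\ge t_0$ are good.
\fin

\begin{coro}
If resonant directions exist, then the angles between them are multiples of $\pi/n$ for some
even $n\le N$. The set $w(\Omega)$ contains every $w\ne0$ which lies on none of the lines
$\Im(we)=0$ with $e$ resonant.
\label{angles}
\end{coro}

\pf Let $n$ be the multiplicity of $f$ at $a=\infty$. It is even. If there is a resonant
direction, then $f(\infty)$ is real. By (\ref{real}), $F(z,\cdot)$ takes this value with
multiplicity $n$ both at $k=\infty$ and at $k=0$. So $n\le N$. After a real M\"obius
transformation $f\sim Ca^{-n}$. Since $\xi_e\sim ae$, the number $Ce^n$ is real for every
resonant $e$.

A boundary point of $w(\Omega)$ is the value of $w$ at a limit torus with nonempty contact
set. By Proposition \ref{charts}(ii) it is $0$ or lies on one of the lines. Every component of
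the complement of these lines and of $0$ meets $w(\Omega)$ near infinity, so it is contained
in $w(\Omega)$.
\fin

\section{The case of two directions}

\begin{prop}
If there are exactly two resonant directions up to sign, then they are orthogonal.
\label{two}
\end{prop}

\pf Suppose not. We may take them to be $e_1$ and $e_2=e^{i\alpha}e_1$ with
$0<\alpha<\pi/2$. Put
$$\xi=\xi_{e_1}=r+iv,\qquad \eta=-i\xi_{e_2}=u+is .$$
Then $(u,v)$ are linear coordinates in the $w$-plane. By Corollary \ref{angles}, $r$ and $s$
are real-analytic functions of $(u,v)$ in the four open quadrants. They are odd and bounded on
bounded sets. A limit torus with nonempty contact set has $uv=0$. For any two limit tori,
(\ref{contr}) gives
\begin{equation}
\Delta u\,\Delta r+\Delta v\,\Delta s=(|\Delta a|^2-|\Delta b|^2)\sin\alpha\ \ge0 ,
\label{mono}
\end{equation}
with strict inequality for different complex tori. By (\ref{inf}),
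\begin{equation}
r=\frac{u-v\cos\alpha}{\sin\alpha}+O(|w|^{-1}),\qquad
s=\frac{v-u\cos\alpha}{\sin\alpha}+O(|w|^{-1}).
\label{asym}
\end{equation}
Applying (\ref{area}) to $\partial\theta/\partial\xi$, we obtain on $\Omega$
\begin{equation}
\Re\frac{d\eta}{d\xi}=\sin\alpha\,
\Bigl\langle\Bigl|\frac{\partial k}{\partial\xi}\Bigr|^2
\Bigl(1-\frac{\lambda^2}{|k|^4}\Bigr)\Bigr\rangle .
\label{period}
\end{equation}
We will show that at the last torus with nonempty contact set on the $u$-axis the integral in
(\ref{period}) must both converge and diverge.

\medbreak\noindent
{\it Step 1. The coordinate axes.} Let $k$ be a limit torus with $v=0$, $u\ne0$. By
Proposition \ref{charts} there is a disc $U$ in the $\xi$-plane, centred at $r(k)$, such that
$U\setminus\R\subset\xi(\Omega)$ and $u$ is continuous on $U$. The function $\eta$ extends
continuously to each closed half-disc.

For every $z$ outside the contact set of $k$, the function $k(z;\xi)$ is holomorphic at the
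centre of $U$ with nonzero derivative. By (\ref{period}) and Fatou's lemma,
$\partial u/\partial r$ has a positive lower bound near the centre. So $u$ increases strictly
along the diameter. By (\ref{mono}), $r$ is then determined by $u$ for limit tori with $v=0$,
$u\ne0$. Thus $r(u,v)$ is continuous across the $u$-axis outside the origin. In the same way
$s(u,v)$ is continuous across the $v$-axis.

\medbreak\noindent
{\it Step 2. A comparison of two quadrants.} The real and imaginary parts of
$d\xi\wedge d\eta=0$ say that $r\,du+s\,dv$ is closed and that $dr\wedge ds=du\wedge dv$. By
Step 1 there is a continuous even function $E$ on the plane such that in each open quadrant
$$E_u=r,\qquad E_v=s,\qquad \det D^2E=1 .$$
The Hessian is positive definite by (\ref{mono}). On the closed first quadrant put
$$W(u,v)=E(u,-v)-E(u,v).$$
This function vanishes on both axes, since $E$ is even. By (\ref{asym}),
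$$W_u=2v\cot\alpha+O(|w|^{-1}),\qquad W_v=2u\cot\alpha+O(|w|^{-1}).$$
Integrating from the nearer axis, we get $W\ge0$ for large $|w|$. As the difference of two
convex solutions of $\det D^2E=1$, the function $W$ satisfies a linear elliptic equation
without lower order terms. Hence $W\ge0$ everywhere. Its normal derivatives on the axes give,
for $u,v>0$,
\begin{equation}
r(+0,-v)\ge r(+0,v),\qquad s(u,+0)+s(u,-0)\le0 .
\label{sides}
\end{equation}

The coordinate $\xi$ maps the quadrants $\{u>0,\ \pm v>0\}$ onto the domains
$V_\pm=\{\pm v>0,\ r>r(+0,v)\}$. By (\ref{sides}), the mirror image $V$ of $V_-$ lies in $V_+$.
So
$$G(\xi)=\eta(\xi)-\overline{\eta(\bar\xi)}$$
is holomorphic on $V$, with $\Re G=u(\xi)-u(\bar\xi)$.

At a boundary point of $V$ with $v>0$ we have $u(\bar\xi)\to0$. Along a sequence tending to a
real boundary point, either $u(\bar\xi)\to0$, or a subsequence has a positive limit. In the
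second case Step 1 shows that $u(\xi)$ has the same limit. At infinity
$\Re G=2v\cos\alpha+o(1)$. By the maximum principle, $\Re G>0$ on $V$.

Let $U$ be a disc from Step 1 on which $u>0$. Then $\Re G=0$ on its diameter, so $G$ extends
holomorphically to $U$. By Hopf's lemma,
$$\partial_r\Im G=-\partial_v\Re G<0$$
on the diameter. Also $\Im G\le0$ there, by (\ref{sides}). Consequently
\begin{equation}
G'\ne0\quad\mbox{and}\quad\Im G<0\qquad\mbox{on }U\cap\R .
\label{hopf}
\end{equation}

\medbreak\noindent
{\it Step 3. The last torus.} Let $u_0>0$ be the maximum of $u$ over the limit tori with
nonempty contact set. Let it be attained at $k_0$, and put $r_0=\xi(k_0)$,
$\eta_0=\eta(k_0)$. Take the disc $U$ about $r_0$. The slit disc
$U'=U\setminus(-\infty,r_0]$ lies in $\xi(\Omega)$, and its tori converge to $k_0$ as
$\xi\to r_0$. By (\ref{hopf}), $\Im\eta_0<0$.

For fixed $u\ge u_0$, the function $s$ increases continuously from $-\infty$ to $+\infty$ with
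$v$. Hence $\eta(\Omega)$ contains the closed half-plane $\Re\eta\ge u_0$ except for the point
$\eta_0$. In particular it contains $\bar\eta_0$.

Write $f=\psi(\eta)$. By Proposition \ref{refl} for $e_2$ and the evenness of $f$, we have
$\psi(\eta)=\overline{\psi(\bar\eta)}$ for large $|\eta|$, and therefore for $\Re\eta>u_0$. The
right-hand side is meromorphic near $\eta_0$. Thus, after shrinking $U$, the function $f$ on
$U'$ is given by a function of $\eta$ meromorphic at $\eta_0$. It is also given by a function of
$\xi$ meromorphic at $r_0$. The latter is real on the real axis, since by Proposition
\ref{charts}(ii) real points with regular values of $f$ accumulate at $r_0$.

After a real M\"obius transformation we may assume that $c_0=f(k_0)$ is finite. Then
$$f-c_0=\pm t^m=\tilde t^{\,l},$$
where $t$ is a coordinate centred at $\xi=r_0$, real and increasing on the real axis, and
$\tilde t$ is a coordinate centred at $\eta=\eta_0$. With $\nu=m/l$ we get a convergent
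expansion
$$\eta=\eta_0+\sum_{j\ge1}\eta_jt^{j\nu},\qquad\eta_1\ne0,\quad|\arg t|<\pi .$$
The image $\eta(U')$ contains all points near $\eta_0$ with $\Re\eta>u_0$, so $\nu\ge1/2$.
Further,
$$G=\eta_0-\bar\eta_0+\sum_{j\ge1}(\eta_j-\bar\eta_j)\,t^{j\nu}$$
is holomorphic at $t=0$ with nonzero derivative. Hence $j\nu=1$ for some $j$. So either
$\nu=1$, or $\nu=1/2$ and $\eta_1$ is real. In both cases $\Re(d\eta/d\xi)$ is bounded along
the upper side of the slit near $r_0$. By (\ref{period}) and Fatou's lemma,
\begin{equation}
\int_{\{\rho>0\}}\Bigl|\frac{\partial k}{\partial\xi}(z;r_0)\Bigr|^2(1-e^{-4\rho})\,dx\,dy<\infty,
\qquad \rho=\log\frac{|k_0|}{\sqrt\lambda} .
\label{finite}
\end{equation}

\medbreak\noindent
{\it Step 4. Divergence.} If $\rho(z)>0$, then $\xi$ is a coordinate at $k_0(z)$. So
$F(z,\cdot)-c_0$ has a zero of order $m$ there, and by (\ref{real}) another zero of order $m$
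at $\lambda/\overline{k_0(z)}$.

Let $\rho(z)=0$. By Proposition \ref{charts}, $\xi$ is holomorphic and injective in the part of
$D_z$ near $k_0(z)$. On the adjacent arc of $\partial D_z$ we have $v=0$ and $u\le u_0$, so $\xi$
is real and at most $r_0$ there. By reflection, $\xi-r_0$ is holomorphic at $k_0(z)$ and has a
zero of even order. By injectivity the order is two. So $F(z,\cdot)-c_0$ has a zero of order
$2m$.

Thus, for $z$ near a point of the contact set, the zeros of $F(z,\cdot)-c_0$ near $k_0(z)$ are
exactly $\vartheta_\pm=\vartheta_0(z)\pm i\rho(z)$, each counted $m$ times. Their power sums are
contour integrals, which are smooth in $z$. Hence $\rho^2$ is smooth. The square root of a
smooth nonnegative function is locally Lipschitz, so $\rho$ is Lipschitz near such a point.

Moreover,
$|t|^m=|F-c_0|\le C|\vartheta-\vartheta_+|^m|\vartheta-\vartheta_-|^m$. This gives
$|\partial t/\partial\vartheta|\le C'\rho$ at $k_0(z)$. Near the contact set the integrand in
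(\ref{finite}) is therefore at least a positive multiple of $1/\rho$.

By Propositions \ref{charts}(ii) and \ref{caustic}(i), $k_0$ is a limit of tori whose contact
sets contain non-contractible closed curves with classes parallel to $e_1$. So $\rho$ has a
zero on every closed straight line of direction $e_2$. Since $w(k_0)\ne0$, there is an open
family of these lines on which $\rho\not\equiv0$. On each of them the integral of $1/\rho$ over
$\{\rho>0\}$ diverges, because $\rho$ is Lipschitz at its zeros. This contradicts
(\ref{finite}).
\fin

\section{Liouville metrics}

We can now prove the results announced in the Introduction.

\begin{theo}
Let the geodesic flow of a $C^\infty$ metric $\lambda\,dz\,d\bar z$ on $\C/\Lambda$ have a
rational integral of degree $N$. Assume that there is no even $n\le N$ for which $\Lambda$
contains three pairwise non-parallel vectors whose mutual angles are multiples of $\pi/n$.
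Then the metric is a Liouville metric.

The assumption holds for every lattice if $N\le3$. It holds for every $N$ if
$\Lambda={\bf Z}+\tau{\bf Z}$ with $\tau$ transcendental.
\label{main}
\end{theo}

\pf By Corollary \ref{angles} there are at most two resonant directions up to sign.

Suppose that there is at most one. We may assume that it is $e=1$. By Proposition
\ref{charts}, $\xi_1$ is holomorphic on $D_z$, and its imaginary part vanishes on
$\partial D_z$. The same holds for $\xi_1-k-\lambda/k$, which tends to zero at infinity by
(\ref{inf}). Hence $k+\lambda/k=\xi_1$ is constant on each complex torus. The form
$\theta=\xi_1dx+i(k-\lambda/k)dy$ is closed. So $4\lambda=\xi_1^2-(k-\lambda/k)^2$ does not
depend on $x$.

Suppose that there are two. By Proposition \ref{two} we may take them to be $1$ and $i$. Near
$a=\infty$ define anti-holomorphic involutions $\sigma_e$ by
$\xi_e\circ\sigma_e=\overline{\xi_e}$. By Proposition \ref{refl}, $f\circ\sigma_e=\bar f$ for
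$e=1,i$. The germ $-\sigma_1\sigma_i$ is tangent to the identity and preserves the non-constant
function $f$. So it is the identity, and $\sigma_1=-\sigma_i$. It follows that $\sigma_1$
conjugates both $a+b$ and $a-b$. Thus $b(\bar a)=\overline{b(a)}$, or $a(\bar w)=\overline{a(w)}$.
By analyticity the last identity holds in all four open quadrants of the $w$-plane.

The preimage $\Omega_1\subset\Omega$ of the first quadrant is simply connected, and near
infinity it is a quadrant of the $a$-plane. Map it conformally onto the upper half-plane by a
function $\Phi\sim a^2$. Extend $\Phi$ to the preimages of the other quadrants by
$\Phi(-a)=\Phi(a)$ and $\Phi(\bar a)=\overline{\Phi(a)}$. By reflection,
$\Phi=a^2+\Phi_0+O(a^{-2})$ with $\Phi_0\in\R$.

Consider $\Phi$ on $D_z$. In the charts of Proposition \ref{charts}(iii), the maps
$a\mapsto\bar a$ and $a\mapsto-\bar a$ are the reflections in the real axes of $\xi_1$ and
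$\xi_i$. The function $\Im\Phi$ tends to zero on these axes and on $\partial D_z$. Hence $\Phi$
is holomorphic on $D_z$, and $\Phi-k^2-\lambda^2/k^2$ is a real constant there. By (\ref{inf})
this constant is $\Phi_0-2k_1(z)$. So $k_1$ is real. Then $\lambda_{zz}=(k_1)_{z\bar z}$ is real,
which means that $\lambda_{xy}=0$.

Finally, three such vectors require $n\ge4$. If they exist, then rational multiples of them
form a triangle with angles in $\pi{\bf Q}$. By the law of sines the ratio of two of the
vectors is an algebraic number, and so is $\tau$.
\fin

For analytic metrics no assumption on the common zeros of $P$ and $Q$ is needed.

\begin{theo}
Let $\tau$ be transcendental. Suppose that the geodesic flow of a real-analytic metric
$\lambda\,dz\,d\bar z$ on $\C/({\bf Z}+\tau{\bf Z})$ has an integral which is independent of $H$
and is a rational function of the momenta with real-analytic coefficients. Then the metric is a
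Liouville metric.
\label{analytic}
\end{theo}

\pf Let $I$ be the integral. The Laurent coefficients of $I(z,tp)$ at $t=\infty$ are homogeneous
rational integrals. One of them, say $I_d$ of degree $d$, is independent of $H$. Put
$F=I_d^2/H^d$.

Locally write $F=P/Q$ with $P$, $Q$ coprime over the ring of analytic germs. Then $P$ divides
$\{H,P\}$ and $Q$ divides $\{H,Q\}$, as in \cite{Kr1}. So the common zeros of $P$ and $Q$ on the
complexified level form an invariant analytic set of dimension at most one. We show that it has
no points over $T$.

Its real part is compact, so it consists of closed geodesics. Suppose that there is one. The
complexified Poincar\'e map preserves the area form $\omega$ and the function $F$, which is
indeterminate at the fixed point. The map lifts to the minimal resolution of this indeterminacy.
There is an exceptional curve on which $F$ is not constant, and an iterate of the map fixes this
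curve pointwise. At a generic point of the curve $dF\ne0$. So the iterate preserves a nonzero
holomorphic form $\omega/dF$ on each nearby level curve of $F$, and has a fixed point on it. A
germ preserving such a form preserves its primitive. Its order is therefore finite, and it is
bounded in terms of the order of vanishing of the form.

Hence an iterate of the Poincar\'e map is the identity. By analyticity all geodesics are closed
with a common period. This is impossible on a torus, where the shortest closed geodesics in
primitive classes have unbounded lengths.

A non-real common zero gives, after complex conjugation if necessary, a point of $Z$ at which the
meromorphic function $F$ is indeterminate. Then two non-real levels of $F$ are compact curves
without common components which meet. This is impossible, since the intersection form of
$Z\cong T\times\mbox{disc}$ vanishes.

So $F$ is a rational integral in the sense of the Introduction, and Theorem \ref{main} applies.
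\fin

\begin{coro}
Let $\tau$ be transcendental, and let $\lambda$ and $V$ be real-analytic. If the conservative
system with the Hamiltonian $H+V$ has an additional integral, rational in momenta with
real-analytic coefficients, then after a rotation of $z$
$$\lambda=\lambda_1(x)+\lambda_2(y),\qquad V=\frac{V_1(x)+V_2(y)}{\lambda_1(x)+\lambda_2(y)} .$$
\end{coro}

\pf Let $I$ be the integral. For all but countably many $h>\max V$, one of $I(p)+I(-p)$ and
$I(p)I(-p)$ is defined and non-constant on the level $H+V=h$. Being even, it agrees there with a
quotient of homogeneous polynomials of equal degrees. By the Maupertuis principle and Theorem
\ref{analytic}, $(h-V)\lambda\,dz\,d\bar z$ is a Liouville metric. By periodicity one of its axes
can be taken parallel to a lattice vector. So the same axes serve for two different values of
$h$, and both $\lambda$ and $V\lambda$ split.
\fin

\end{document}
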